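# A converse theorem with motivic twists

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a converse theorem for Euler products of every degree in which the $\Gamma$-factors are arbitrary and all the twists are attached to Galois representations. We deduce that the Hasse–Weil conjecture implies Langlands' reciprocity conjecture. More precisely, if the $L$-functions of pure $\ell$-adic representations have the predicted holomorphic continuation and functional equation, then every irreducible pure representation over a totally real or CM field has the $L$-function of a cusp form.

**Contents**

1. Introduction
2. Definitions, notation and prerequisites
3. Outline of the proof
4. Test functions
5. Poincaré series
6. Major arcs and eigenfunctions
7. Conclusion of the proof

References

## 1. Introduction

The central conjecture about the Selberg class $\mathcal S$ is that its members are automorphic $L$-functions. It holds in degrees below 2, by work of Conrey–Ghosh [CG] and Kaczorowski–Perelli [KP1]. In [KP2] the latter authors proved it for degree 2 and conductor 1, assuming nothing about the shape of the $\Gamma$-factors; see [BLZ] for recent work on other conductors. In higher degree the known criteria involve twists. Characters suffice in degrees 2 and 3, by Weil [We] and Jacquet–Piatetski-Shapiro–Shalika [JPS1]. In degree $n\ge4$, the theorem of Cogdell–Piatetski-Shapiro [CP] requires twists by cusp forms on $GL_j$, $j\le n-2$, of arbitrary archimedean type.

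This is an obstacle for the main source of conjectural members of $\mathcal S$, namely motives. The twist of a motive by a Dirichlet character is a motive, so over $\mathbb Q$ the Hasse–Weil conjecture implies automorphy in dimensions 2 and 3. But that conjecture says nothing about twists by general Maass forms, and to our knowledge the implication has remained open in every dimension $n\ge4$. Here we prove it in all dimensions.

Fix a prime $\ell$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. We call an $\ell$-adic Galois representation *pure of weight* $\mathsf w$ if it is semisimple, unramified almost everywhere and de Rham above $\ell$, and its Frobenius eigenvalues at almost all places are Weil numbers of weight $\mathsf w$. We use the Hasse–Weil conjecture as formulated by Taylor [Ta, Conjecture 2.1].

**Conjecture HW.** *Let $V$ be an irreducible pure representation of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ of weight $\mathsf w$, not a power of the cyclotomic character. Then its Hodge–Tate weights are symmetric about $\mathsf w/2$, $L(s,V)$ is entire, and the completed function $\Lambda(s,V)$ is bounded in vertical strips and satisfies $\Lambda(s,V)=\varepsilon(s,V)\Lambda(1-s,V^\vee)$.*

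**Theorem 1.1.** *Assume Conjecture HW. Let $K$ be a totally real or CM field and $\rho$ an irreducible pure representation of $\mathrm{Gal}(\overline K/K)$, of dimension $n$ and weight $\mathsf w$. Then there is a unitary cuspidal representation $\pi$ of $GL_n(\mathbb A_K)$ whose Satake parameters at almost all places are the normalized Frobenius eigenvalues of $\rho$, and*
$$L(s+\mathsf w/2,\rho)=L(s,\pi).$$

No regularity, oddness or self-duality is required. For example, Conjecture HW implies the automorphy of all abelian varieties and all Artin representations over such fields. In the other direction, the analytic properties of $L(s,\pi)$ are known by Godement–Jacquet.

Theorem 1.1 is deduced from an unconditional converse theorem. A *datum of rank $n$* over a number field $K$ is a family $\Pi=(\Pi_v)$ of irreducible admissible representations of $GL_n(K_v)$, $v$ finite, with two properties. Almost all $\Pi_v$ are unramified, with Satake parameters $\ll q_v^{c}$ for some $c$, and the central characters are the local components of a unitary Hecke character. A rational prime is *good* if $K$ and $\Pi$ are unramified above it.

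Let $E$ be a CM field, and fix an isomorphism $E_w\simeq\mathbb C$ at each archimedean place. For $k\in\mathbb N$, let $\mathcal T_k$ be the set of representations $\Sigma$ of $GL_{2n+1}(\mathbb A_E)$ which are isobaric sums of conjugate self-dual cuspidal representations and have, at every archimedean place, the parameter
$$\bigoplus_{j=1}^{2n+1}(z/\bar z)^{jk}.\tag{1.1}$$
These representations are known to correspond to pure Galois representations.

A datum $\Pi$ over $E$ is *regular under motivic twists* if for every finite order Hecke character $\eta$ there are infinitely many $k$ with the following property. For all $\Sigma\in\mathcal T_k$ the function $L(s,\Pi\eta\times\Sigma)$ is entire, of finite order in vertical strips, and
$$\gamma(s)L(s,\Pi\eta\times\Sigma)=\omega\,\varepsilon(s,\Pi\eta\times\Sigma)\,\overline\gamma(1-s)L(1-s,\widetilde\Pi\eta^{-1}\times\widetilde\Sigma).\tag{1.2}$$
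Here $L$ and $\varepsilon$ are products over the finite places, $|\omega|=1$, and $\gamma(s)$ is any $\gamma$-factor in Selberg's sense, see (2.1). Both $\omega$ and $\gamma$ may depend on $\eta$ and $k$, but not on $\Sigma$. A datum over a totally real field $K$ is regular under motivic twists if its local base change to $KE_0$ is so for every imaginary quadratic field $E_0$.

**Theorem 1.2.** *Let $\Pi$ be a datum of rank $n$ over a totally real or CM field $K$, regular under motivic twists. Then there is an isobaric automorphic representation $\pi$ of $GL_n(\mathbb A_K)$ such that $\pi_v\simeq\Pi_v$ at all places above good primes.*

Conversely, unitary cuspidal representations satisfy the hypothesis, by Rankin–Selberg theory. As in [KP2], the $\Gamma$-factors are not prescribed in advance.

**Corollary 1.1.** *Let $F\in\mathcal S$ be the $L$-function of a datum of rank $n$ over $\mathbb Q$ which is regular under motivic twists. Then $F$ is an automorphic $L$-function. In particular, its degree is $n$ and its conductor is an integer.*

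The usual proof of a converse theorem inverts a complete spectral expansion, which is impossible with twists of a single archimedean type. We replace it by three steps.

(a) We sum (1.2) over the cusp forms of one weight and of very large level on the unitary group $U(n+1,n)$. This gives an identity between two Poincaré series, and the first of them reduces to an exponential sum formed with the coefficients of $\Pi$.

(b) At an auxiliary prime we arrange that the root numbers act as a translation, which moves the second series into the open Bruhat cell. The product formula then shows that the exponential sum is concentrated on very small major arcs.

(c) This concentration forces the Fourier expansions attached to the rational mirabolic subgroups of $GL_n$ to vary continuously with the subgroup. From this we construct an automorphic form.

Section 3 gives more details.

**Remark 1.1.** Conjecture HW is used only for constituents of representations built from $\rho$, finite order characters and the Galois representations of the $\Sigma\in\mathcal T_k$. For large $k$ the latter come from geometry [Shin]. Hence Theorem 1.1 also holds if hypothesis and conclusion are both restricted to Tate twists of subquotients of the cohomology of smooth projective varieties.

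**Remark 1.2.** The proof needs the twists to be holomorphic, so the meromorphic continuation supplied by potential automorphy is not enough. It also says nothing about a function in $\mathcal S$ for which only one functional equation is known.

## 2. Definitions, notation and prerequisites

**2.1. Definitions and notation.** We put $\sigma=\Re s$ and $\overline f(s)=\overline{f(\bar s)}$, and refer to [CG] for the axioms of $\mathcal S$. A $\gamma$-factor is a function
$$\gamma(s)=Q^s\prod_j\Gamma(\lambda_js+\mu_j),\qquad Q,\lambda_j>0,\quad\Re\mu_j\ge0.\tag{2.1}$$
The standard additive character, composed with the trace, is denoted by $\psi$. We identify representations of general linear groups over local fields with their Langlands parameters.

Until Section 7 we work over a CM field $E$ with maximal real subfield $E^+$ and ring of integers $\mathcal O$. Places of $E^+$ and $E$ are denoted by $v$ and $w$, and $|\cdot|_w$ is normalized so that the product formula holds. We put
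$$\nu=[E:\mathbb Q],\qquad m=n\nu,\qquad r=2n+1.$$

Let $G/E^+$ be the unitary group $\{g\in GL_r: gJ_r{}^t\bar g=J_r\}$, where $J_r$ is the antidiagonal matrix of ones. Let $N$ be its upper unipotent subgroup, with the character
$$\psi_N(u)=\psi(u_{12}+\dots+u_{n,n+1}),$$
and let $P$ be the upper parabolic subgroup of type $(n,1,n)$. For $h\in GL_n$ over $E$ put $\hat h=\mathrm{diag}(h,1,J_n{}^t\bar h^{-1}J_n)\in P$. For a column $x\in E_\infty^n$, let $u(x)$ be an element of the unipotent radical of $P$ whose $(1,2)$-block is $x$. We write $N_n$ for the upper unipotent subgroup of $GL_n$, $e_n=(0,\dots,0,1)$, and $\mathbf K_v$ for the standard maximal compact subgroups.

By the *minors* of $g\in G$ we mean the $n\times n$ minors of its last $n$ rows. They are invariant under left multiplication by $N$. The *last minor* is formed with the last $n$ columns, and $g\in P$ if and only if all the other minors vanish. If the last $n$ rows are $(C,\mathbf b,C')$, with $\mathbf b$ the middle column, we put
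$$\Delta_0(g)=\det C,\qquad\Delta(g)=\mathrm{adj}(C)\,\mathbf b.$$
The entries of $\Delta(g)$ are minors, up to sign. Right multiplication by $u(x)$ and by $\hat h$ sends $(\Delta_0,\Delta)$ respectively to
$$(\Delta_0,\ \Delta_0x+\Delta)\qquad\text{and}\qquad\det h\cdot(\Delta_0,\ h^{-1}\Delta).\tag{2.2}$$

**2.2. Prerequisites.** We use the following known results.

*Local factors.* The function $\gamma_w(s,\phi)=\varepsilon(s,\phi,\psi)L(1-s,\tilde\phi)/L(s,\phi)$ is multiplicative and depends only on the semisimplification of $\phi$. If $\phi$ has no unramified constituent it is a monomial in $q_w^{-s}$, and for unramified $\lambda$
$$\gamma_w(s,\phi\otimes\lambda)=\lambda(\varpi_w)^{f}\gamma_w(s,\phi),\tag{2.3}$$
where $f$ is the conductor exponent of $\phi$ plus $\dim\phi$ times the exponent of the different. Suppose that a character $\mu$ of $\mathbb Q_p^\times$ satisfies $\mu(1+x)=\psi(jx/p^2)$ on $p\mathbb Z_p$, with $p\nmid j$. Then only one coset of $1+p\mathbb Z_p$ contributes to its Gauss sum, and
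$$\gamma_p(s,\mu)=p^{1-2s}\mu^{-1}(j/p^2)\psi(j/p^2).\tag{2.4}$$

*Base change.* A globally generic cuspidal representation $\tau$ of $G$ has a base change $\mathrm{BC}(\tau)$, which is an isobaric sum of conjugate self-dual cuspidal representations [CPS], [GRS]. It is the local base change at the archimedean places and at the finite places where $\tau$, $E$ and $\psi$ are unramified. Indeed, the construction gives this outside any non-empty finite set of finite places containing the ramified ones, and an isobaric representation is determined by almost all its components [JS].

For a Hecke character $\mu$, the partial $L$-function of $\tau\times\mu$ satisfies a functional equation with Shahidi's local factors [Sh2, Theorem 3.5]. At archimedean places, and where $\tau_v$ is a constituent of a principal series, these agree up to monomials with the factors of the base-changed parameter.

*The unramified computation.* Let all data be unramified at $v$. Let $W_{\Pi_v}$ and $W_{\tau_v}$ be the normalized spherical Whittaker functions, for $\psi$ and $\overline\psi_N$ respectively. Then for large $\sigma$
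$$\int_{N_n\backslash GL_n(E_v)}W_{\Pi_v}(h)W_{\tau_v}(\hat h)|\det h|^{s-\frac{n+1}2}dh=\frac{L(s,\Pi_v\times\mathrm{BC}(\tau_v))}{L(2s,\Pi_v,\mathrm{As})},\tag{2.5}$$
where the denominator is the Asai factor. By the Casselman–Shalika formula, this is Littlewood's Cauchy identity for symplectic characters at inert $v$, and its analogue for rational characters of $GL_r$ at split $v$; see [Tam], [Ch], [Koi].

*Galois representations.* For $\Sigma\in\mathcal T_k$ there is a pure representation $\rho_\Sigma$ of $\mathrm{Gal}(\overline E/E)$ of weight 0 whose Frobenius-semisimple Weil–Deligne representation at every finite place $w$ is $\Sigma_w$. Its Hodge–Tate weights at each embedding are $\pm\{k,2k,\dots,rk\}$, the sign depending only on the embedding. See [BGGT, Theorem 2.1.1] and [Ca].

## 3. Outline of the proof

Let $S$ be a suitable finite set of primes. Let $\mathcal W$ be a Whittaker function on $GL_n(\mathbb A_E)$ which outside $S$ and $\infty$ is the spherical one attached to $\Pi$. For a non-zero row $y\in E^n$ put
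$$U(y,h)=\sum_{\substack{\delta\in N_n(E)\backslash GL_n(E)\\ e_n\delta=y}}\mathcal W(\delta h).\tag{3.1}$$
In the classical converse theorems one proves that this is independent of $y$. We prove instead that it extends continuously to $y\in E_{S\infty}^n$, the product of the completions above $S$ and $\infty$. This is enough, and it lets us choose the components of $\mathcal W$ at those places without reference to $\Pi$.

In Section 4 we construct test functions on $G$, using two auxiliary primes. The prime $p_1$ carries a large level $R$, and $p_2$ is the only prime where the root number varies. In Section 5 we form the Poincaré series and show that the Fourier transform of $y\mapsto U(y,h)$ is negligible off the major arcs. The essential point is that the conductor $R^m$ in the functional equation is exactly balanced by the divisibility of $\Delta_0$ and $\Delta$ at $p_1$. In Section 6 we deduce the continuity and construct the automorphic form. Section 7 contains the descent to totally real fields and the application to Galois representations.

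Several ingredients are borrowed. Highly ramified twists are used as in [CKPS], where the argument of Lemma 4.2 also appears. The groups at $p_1$ are split analogues of the newform groups of Miyauchi and Atobe–Oi–Yasuda (see [Ch]), and the types at $p_2$ are due to Howe [Ho]. The link between local factors and Bruhat cells is familiar from local converse theorems; see [YZ] for products of two factors. Venkatesh [Ve] used averages over a family to study the converse theorem for $GL_2$.

## 4. Test functions

Let $\Pi$ be a datum over $E$, regular under motivic twists, and fix a good prime $p_0$. Twisting $\Pi$ by a finite order character or by $|\cdot|^{it}$ affects neither the hypothesis nor, by [JS], the conclusion at primes where the character is unramified. So we may assume that the Hecke character attached to the centre is trivial on $\mathbb R_{>0}\subset E_\infty^\times$.

Choose distinct good primes $p_1,p_2>r+1$, different from $p_0$ and totally split in $E$. For each $v\mid p_1p_2$ choose $w\mid v$, and use it to identify $G(E_v^+)$ with $GL_r(\mathbb Q_p)$.

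First twist $\Pi$ by a finite order character which is trivial above $p_0p_1$ and at the chosen places $w\mid p_2$, and which at their conjugates $\bar w$ sends $1+x$ to $\psi(x/p_2^2)$ for $x\in p_2\mathbb Z_{p_2}$. Let $S$ consist of $p_1$ and the primes which are now not good; thus $p_0\notin S$. We write $v\in S$ for places above $S$.

Next twist by $\chi\circ N_{E/\mathbb Q}$, where the Dirichlet character $\chi$ is ramified exactly at $S\setminus\{p_2\}$, and sufficiently highly. Then for $w$ above $S\setminus\{p_2\}$,
$$\Pi_w\text{ has no unramified constituent and has the same conductor as }\Pi_{\bar w}.\tag{4.1}$$
Above $p_1$, each $\Pi_w$ is an unramified representation twisted by $\chi$. We let $R$ be any power of $p_1$ exceeding the $p_1$-part of the conductor of $\chi$.

For an archimedean matrix $a$, let $\|a\|$ be the largest absolute value of an entry.

**Lemma 4.1.** *For every $k$ there is a generic discrete series representation $\tau_\infty$ of $G(E^+_\infty)$ whose contragredient has base change (1.1). Its $\mathbf K_\infty$-finite Whittaker functions satisfy*
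$$W(ua\kappa)\ll\|a\|^{-k}$$
*in the Iwasawa decomposition.*

*Proof.* Consider one real place. Every discrete series packet has a generic member [Kos], [Vo], and the non-degenerate characters of $N$ are all conjugate. Write $a=\mathrm{diag}(t_1,\dots,t_n,1,t_n^{-1},\dots,t_1^{-1})$ and $y_j=t_j/t_{j+1}$, with $t_{n+1}=1$.

On the chamber $y_j\le1$, the leading exponents of $\tau_\infty$ are $\prod y_j^{b_j}$ times the square root of the modulus character. Each $b_j$ is a sum of differences of coordinates of the infinitesimal character, hence a multiple of $k$. It is positive by square integrability. By [Wa2, §15.2] the leading exponents control Whittaker functions up to logarithms. So on this chamber the Whittaker function of any smooth vector is bounded by $\prod y_j^k$ times a continuous seminorm of the vector.

For general $a$, absorb into the vector the factor of $a$ corresponding to the $y_j>1$. This costs a fixed power of $\max y_j$. Repeated differentiation along the root space of the largest $y_j$ gains an arbitrary power of it. Hence $W(a\kappa)\ll\prod\min(y_j,y_j^{-1})^k\le\|a\|^{-k}$. ∎

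We fix such a function $W_\infty$ with $W_\infty(1)\ne0$. The integer $k$ is chosen in Section 5.

**Lemma 4.2.** *Let $\tau$ be globally generic, cuspidal and unramified outside $S$, and let $\tau_v$ be a constituent of a principal series for all $v\in S$. Then for $w\in S$ the semisimplification of $\mathrm{BC}(\tau)_w$ is the base change $\phi_w$ of the inducing character.*

*Proof.* Let $\mu_w$ be a character of finite order. Extend it to a Hecke character $\mu$ so ramified at the other places of $E$ above $S$ that they contribute only monomials to the functional equations of $\tau\times\mu$ and $\mathrm{BC}(\tau)\times\mu$. Comparing these equations, we see that $\gamma_w(s,\mathrm{BC}(\tau)_w\mu_w)$ and $\gamma_w(s,\phi_w\mu_w)$ have the same divisor.

For any $\phi$, the divisor of $\gamma_w(s,\phi)$ is that of $A(s)/A(s-1)$, where $A(s)=\prod(1-\lambda(\varpi_w)q_w^{-s})$ over the unramified constituents $\lambda$ of $\phi$. This determines $A$. Varying $\mu_w$, we find that the two parameters contain the same characters with the same multiplicities. Since $\phi_w$ is a sum of $r$ characters, the lemma follows. ∎

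For $v\in S$ we now define a compact open subgroup $J_v$ and a character $\theta_v$ of $J_v$ which agrees with $\psi_N$ on $N\cap J_v$.

*The case $v\nmid p_1p_2$.* Let $J_v$ be generated by a standard Iwahori subgroup and the maximal compact subgroup of the diagonal torus. Conjugating by a diagonal element, we make $\psi_N$ trivial on $N\cap J_v$. Put $\theta_v=1$.

*The case $v\mid p=p_1$.* Let $J_v$ be the unit group of the order, written in blocks of sizes $(n,1,n)$,
$$\begin{pmatrix}\mathbb Z_p&\mathbb Z_p&R^{-1}\mathbb Z_p\\ R\mathbb Z_p&\mathbb Z_p&\mathbb Z_p\\ R\mathbb Z_p&R\mathbb Z_p&\mathbb Z_p\end{pmatrix}.\tag{4.2}$$
Put $\theta_v(g)=\chi_R(g_{n+1,n+1})$, where $\chi_R$ is a fixed character of $\mathbb Z_p^\times$ of conductor $R$.

*The case $v\mid p=p_2$.* Here $\psi_N(u)=\psi(\sum_{i<r}\epsilon_iu_{i,i+1})$ with $\epsilon_i=\pm1$. Let $c$ be the lower bidiagonal matrix with $c_{ii}=i$ and $c_{i+1,i}=\epsilon_i$. On $K_1=1+pM_r(\mathbb Z_p)$ consider the character $\theta(1+X)=\psi(p^{-2}\mathrm{tr}\,cX)$. With $a=\mathrm{diag}(p^2,p^4,\dots,p^{2r})$, put
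$$J_v=aK_1a^{-1},\qquad\theta_v(g)=\theta(a^{-1}ga),\qquad T=\big(-c(1+c)^{-1}\big)^n,\qquad t_v=aTa^{-1}.$$

We put $t_v=1$ at all other places, and $t=(t_v)$. For $v\in S$, let $W_v$ be the function supported on $NJ_v$ with $W_v(ug)=\psi_N(u)\theta_v(g)$, and let $W_v'(g)=W_v(gt_v)$.

**Lemma 4.3.** *(i) For $v\in S$ the minors are bounded on the supports of $W_v$ and $W'_v$, uniformly in $R$.*

*(ii) Let $v\mid p_1$. On the support of $W_v$, at both places above $v$, all minors except the last are divisible by $R$, and $\Delta_0,\Delta$ are divisible by $R^n$. Moreover $W_v(\hat h)$ is independent of $R$.*

*(iii) Let $v\mid p_2$. Then $\Delta_0\ne0$ on the support of $W'_v$.*

*Proof.* The order (4.2) is stable under $X\mapsto J_r{}^tXJ_r$, so it describes $J_v$ at both $w$ and $\bar w$. This gives the divisibility in (ii), and (i) is then clear. Further, $W_v(\hat h)$ is supported on $N_nGL_n(\mathcal O_v)$ and equals 1 on $GL_n(\mathcal O_v)$.

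For (iii) it is enough to show that $\Delta_0(T^{-1})\not\equiv0\pmod p$. Work over $\mathbb F_p$, and let $V_j$ be the span of the first $j$ standard column vectors, the first being $\mathbf e$. Since the subdiagonal entries of $c$ are non-zero, $V_j=\{f(c)\mathbf e:\deg f<j\}$. If $\Delta_0(T^{-1})=0$, then $T^{-1}$ maps a non-zero vector of $V_n$ into $V_{n+1}$. Thus
$$(1+c)^nf_1(c)\mathbf e=c^nf_2(c)\mathbf e,\qquad f_1\neq0,\quad\deg f_1<n,\quad\deg f_2\le n.$$
Both sides have degree less than $r$ in $c$, so $(1+X)^nf_1=X^nf_2$. Hence $X^n$ divides $f_1$, which is impossible. ∎

**Proposition 4.1.** *There is a monomial $Y_R(s)$, with $Y_R(s)\ll_\sigma R^{m(1/2-\sigma)}$, having the following property. Let $\tau$ be globally generic, cuspidal and unramified outside $S$, and put $\Sigma=\mathrm{BC}(\tilde\tau)$. If $\varphi\in\tau$ transforms by $\theta_v$ under $J_v$ for every $v\in S$, then*
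$$\prod_{w\in S}\gamma_w(s,\Pi_w\times\Sigma_w)\cdot\varphi=Y_R(s)\,\tau(t)\varphi.$$

*Proof.* Assume $\varphi\ne0$. In each case below, $\tau_v$ turns out to be a constituent of a principal series, so Lemma 4.2 applies. At a split place with inducing characters $\chi_i$, the constituents of $\Sigma_w$ are the $\chi_i^{-1}$ and those of $\Sigma_{\bar w}$ are the $\chi_i$.

Let $v\nmid p_1p_2$. Then $\tau_v$ embeds in an unramified principal series [Cas, Proposition 2.6]. If $v$ splits, the dependence on the $\chi_i$ cancels between $w$ and $\bar w$, by (2.3) and (4.1). Otherwise the constituents of $\Sigma_w$ are unramified characters with product 1, and (2.3) again shows that the factor is independent of $\tau$.

Let $v\mid p_1$. Conjugation by $\mathrm{diag}(I_n,1,R^{-1}I_n)$ turns $J_v$ into the subgroup of $GL_r(\mathbb Z_p)$ whose middle row vanishes modulo $R$ off the diagonal. By [JPS2], the conductor of $\tau_v$ divides $R$. Its central character has conductor exactly $R$. Now the conductor exponents of an irreducible ramified parameter $\phi$ satisfy $a(\det\phi)\le a(\phi)/\dim\phi$. Therefore $\tau_v$ has exactly one ramified constituent, and this is a character extending $\chi_R$. The unramified parts cancel between $w$ and $\bar w$ as before. So the factor is independent of $\tau$. As $\det\Pi_w$ is unitary, its size is $\ll_\sigma R^{2n(1/2-\sigma)}$, and there are $\nu/2$ such places $v$.

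Let $v\mid p=p_2$, and conjugate everything by $a^{-1}$. The eigenvalues $1,\dots,r$ of $c$ are distinct modulo $p$. Hence $\mathbb T=\mathbb Z_p[c]^\times$ is conjugate in $GL_r(\mathbb Z_p)$ to the diagonal group $(\mathbb Z_p^\times)^r$, and it fixes $\theta$. Decompose $\varphi$ into eigenvectors for $\mathbb T$. An eigencharacter $(\chi_i)$ satisfies $\chi_i(1+x)=\psi(ix/p^2)$ on $p\mathbb Z_p$.

Together with $\theta$, such an eigencharacter defines a character of $\mathbb TK_1$ which is a type for the principal series induced from extensions of the $\chi_i$; see [Ho] and [Ro, Theorem 7.7]. Thus $\tau_v$ belongs to such a series. The $\chi_i$ are distinguished by their restrictions to $1+p\mathbb Z_p$, so only one eigencharacter occurs. We apply (2.4) with $j=-i$ at $w$ and $j=i+1$ at $\bar w$. Up to a monomial independent of $\tau$, the two places contribute
$$\prod_{i=1}^r\chi_i\Big(\frac{-i}{p^2}\Big)^n\chi_i\Big(\frac{i+1}{p^2}\Big)^{-n}=\prod_{i=1}^r\chi_i\Big(\frac{-i}{i+1}\Big)^n.$$
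This is the eigenvalue of $T$ on $\varphi$. ∎

## 5. Poincaré series

For finite $v\notin S$, let $W_{s,v}$ be the right $\mathbf K_v$-invariant, left $\psi_N$-equivariant function supported on $N\,\widehat{GL_n(E_v)}\,\mathbf K_v$ such that
$$W_{s,v}(\hat h)=W_{\Pi_v}(h)\,|\det h|^{s+\frac{n+1}2}\,\mathbf 1_{\mathcal O_v^n}(e_nh).\tag{5.1}$$
Define $W'_{s,v}$ in the same way from the conjugate dual datum $\Pi'=\widetilde\Pi^c$. Put
$$W_s=W_\infty\prod_{v\in S}W_v\prod_{v\notin S}W_{s,v},\qquad W'_s=W_\infty\prod_{v\in S}W'_v\prod_{v\notin S}W'_{s,v},$$
$$\mathcal P_s(g)=\sum_{\delta\in N(E^+)\backslash G(E^+)}W_s(\delta g),\qquad\mathcal P'_s(g)=\sum_{\delta\in N(E^+)\backslash G(E^+)}W'_s(\delta g).$$

Let $D_w(g)$ be the largest $w$-adic absolute value of a minor of $g$. Let $D(g)$ be the product of the $D_w(g)$ over finite $w\notin S$, and $D_\infty(g)$ their product over $w\mid\infty$. On the supports of $W_s$ and $W'_s$ the number $D(g)$ is a positive integer, and both functions depend on $s$ only through the factor $D(g)^{-s}$. By Shintani's formula, their parts outside $S\infty$ are at most $D(g)^{c_0-\sigma}$, where $c_0\geq0$ depends only on $\Pi$.

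Put $c_1=2\nu r^2$, $Z(s)=L^S(2s,\Pi,\mathrm{As})$ and $Z'(s)=L^S(2s,\Pi',\mathrm{As})$. Fix $\sigma_0>c_0+c_1+1$ so large that these products, and the twists of $\Pi$ and $\Pi'$ by unitary cusp forms, converge absolutely for $\sigma\ge\sigma_0$. Then put
$$s_0=\sigma_0+c_1+1,\qquad s_1=s_0+\tfrac{n+1}2,\qquad c_2=c_1+m\sigma_0,$$
$$b=ms_1+m+1,\qquad A=90\,b\,(c_2+1).$$
None of these constants depends on $k$. We now fix $k\ge mA+c_1+1$ for which (1.2) holds with $\eta=1$. Implied constants may depend on $k$, but never on $R$.

**Lemma 5.1.** *Uniformly in $g$,*
$$\sum_{\delta}|W_{\sigma_0}(\delta g)|\,(1+D_\infty(\delta g))^A\ll R^{c_1},$$
*and the same holds for $W'_{\sigma_0}$.*

*Proof.* Consider the non-zero terms for which $D(\delta g)=D$ and the archimedean Iwasawa component $a$ of $\delta g$ satisfies $X\le\|a\|<2X$. Each is $\ll D^{c_0-\sigma_0}X^{mA-k}$.

Choose the representative $\delta$ so that the $N(\mathbb A)$-component of $\delta g$ lies in a fixed compact set. Then the finite part of $\delta g$ has denominator dividing $CDR$, with a fixed integer $C$, and its archimedean entries are $\ll X$. The same holds for its inverse, since $G$ is unitary. For two such terms, $\delta'\delta^{-1}=(\delta'g)(\delta g)^{-1}$ therefore has entries of size $\ll X^2$ in $(CDR)^{-2}\mathcal O$. So there are $\ll(DRX)^{c_1}$ terms. Summing over $D$ and dyadic $X$ gives the result. ∎

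**Lemma 5.2.** *For every $g$, the function $\mathcal E(s,g)=Z(s)\mathcal P_s(g)$ extends to an entire function of finite order in vertical strips. For $\sigma\ge\sigma_0$,*
$$\mathcal E(1-s,g)=\omega\,\frac{\overline\gamma(s)}{\gamma(1-s)}\,Y_R(1-s)\,Z'(s)\,\mathcal P'_s(g).$$

*Proof.* Let $\mathcal P^0$ be the part of $\mathcal P_s$ formed by the terms with $D(\delta g)=1$; it is independent of $s$. Lemma 5.1 also holds with $W_\infty$ replaced by any of its derivatives. Hence $\mathcal P^0$, $\mathcal P_s$ and $\mathcal P'_s$ are bounded automorphic forms which generate copies of $\tau_\infty$. A square integrable automorphic representation with tempered archimedean component is cuspidal [Wa1], so all three are cusp forms.

Write $\mathcal P^0=\sum_\tau\varphi_\tau$, a finite sum of non-zero isotypic components. Unfolding the inner product with a cusp form shows that every $\tau$ occurring in any of the three series is globally generic. Thus $\Sigma_\tau=\mathrm{BC}(\tilde\tau)$ belongs to $\mathcal T_k$. The same unfolding, together with (2.5), gives
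$$Z(s)\mathcal P_s=\sum_\tau L^S(s,\Pi\times\Sigma_\tau)\varphi_\tau,\qquad Z'(s)\mathcal P'_s=\sum_\tau L^S(s,\widetilde\Pi\times\widetilde\Sigma_\tau)\,\tau(t)\varphi_\tau.$$
In the second formula we used $\Sigma_\tau^c\simeq\widetilde\Sigma_\tau$. The functions $L^S(s,\Pi\times\Sigma_\tau)$ are entire and of finite order in strips, because the reciprocals of the omitted factors are Dirichlet polynomials. The lemma now follows from (1.2) and Proposition 4.1. ∎

We evaluate these series at
$$g=u(x)\,\widehat{H_\infty^{-1}}\,\hat h,\qquad x\in E_\infty^n,\quad H\in\mathbb N,\quad h\in GL_n(\mathbb A_E),$$
where $H_\infty$ is the scalar $H$ at the archimedean places. We take $R\ge H^b$ with $R\ll H^b$; in particular $R\ge H^{4n}$. We write $X\preceq Y$ for $X\ll\|h\|^{O(1)}Y$, where $\|h\|$ is the adelic height and the constants are independent of $x$, $H$ and $h$. Finally, put
$$\mathcal Q_H(x)=\min_{d\in\mathbb N,\ \xi\in\mathcal O^n}\max\big(d,\ H\|dx-\xi\|\big).$$

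**Lemma 5.3.** *Write $D=D(\delta g)$ and $D_\infty=D_\infty(\delta g)$.*

*(i) If $W_s(\delta g)\ne0$ and $\delta\in P$, then $H^m\preceq DD_\infty$.*

*(ii) If $W_s(\delta g)\ne0$ and $\delta\notin P$, then $RH^m\preceq DD_\infty$.*

*(iii) If $W'_s(\delta g)\ne0$, then $R^mH^{-m}\mathcal Q_H(x)\preceq DD_\infty$.*

*Proof.* Right multiplication by $\hat h$ mixes only minors which take the same number of columns from each of the three blocks. Its total effect on the estimates below is therefore $\preceq1$.

For (i), apply the product formula to the last minor of $\delta$. The element $\widehat{H_\infty^{-1}}$ multiplies its archimedean absolute value by $H^m$, and Lemma 4.3(i) bounds it above $S$.

For (ii), take a non-zero minor of $\delta$ whose set of columns is lexicographically first. It is not the last minor, and it is unchanged by $u(x)$. The element $\widehat{H_\infty^{-1}}$ multiplies its archimedean absolute value by at least $H^{-m}$. The product formula and Lemma 4.3(ii) give $H^{-m}\preceq R^{-\nu}DD_\infty$. This suffices, since $R^{\nu/2}\ge H^{2m}$ and $\nu\ge2$.

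For (iii), let $\Delta_0=\Delta_0(\delta)$ and $\Delta=\Delta(\delta)$. By Lemma 4.3(iii), $\Delta_0\ne0$. Let $\mathfrak a$ be the fractional ideal generated by $\Delta_0$ and the entries of $\Delta$. For $w\mid\infty$ put $X_w=\max(|\Delta_0|,H\|\Delta_0x+\Delta\|)$, computed in $E_w=\mathbb C$ with the ordinary absolute value. Lemma 4.3(ii) and (2.2) give
$$N\mathfrak a^{-1}\preceq R^{-m}D,\qquad\prod_{w\mid\infty}X_w^2\preceq H^mD_\infty.$$
By Minkowski's theorem there is a non-zero $\alpha\in\mathfrak a^{-1}$ with $|\alpha|X_w\le X$ at every $w\mid\infty$, where
$$X^\nu\ll N\mathfrak a^{-1}\prod_{w\mid\infty}X_w^2\preceq R^{-m}H^mDD_\infty.$$
Put $\beta=\alpha\Delta_0\in\mathcal O\setminus\{0\}$ and $d=N\beta$. Then $d\le X^\nu$, and $d/\beta$ is an algebraic integer whose conjugates are at most $X^{\nu-1}$. With $\xi=-(d/\beta)\alpha\Delta\in\mathcal O^n$ we get $H\|dx-\xi\|\le X^\nu$. Hence $\mathcal Q_H(x)\le X^\nu$. ∎

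Let $f_H(x,h)$ be the sum of the terms of $\mathcal P_{s_0}(g)$ with $\delta\in P$.

**Proposition 5.1.** *We have*
$$f_H(x,h)\preceq H^{-b}+H^{bc_2}\mathcal Q_H(x)^{-A/3}.$$

*Proof.* Recall that $|W_s|=D^{\sigma_0-\sigma}|W_{\sigma_0}|$. Lemmas 5.1 and 5.3(ii) give
$$\mathcal P_{s_0}(g)-f_H(x,h)\preceq R^{c_1}R^{-(s_0-\sigma_0)}=R^{-1}.\tag{5.2}$$

Now let $\sigma=\sigma_1:=\sigma_0+A$. By Lemmas 5.1 and 5.3(i),(ii),
$$\mathcal E(s,g)\preceq R^{c_1}H^{-mA}.$$
On the same line, Lemmas 5.1, 5.2 and 5.3(iii) and Stirling's formula give
$$\mathcal E(1-s,g)\preceq|s|^{O(1)}R^{m(\sigma_1-1/2)}R^{c_1}\big(R^mH^{-m}\mathcal Q_H(x)\big)^{-A}\le|s|^{O(1)}R^{c_2}H^{mA}\mathcal Q_H(x)^{-A}.$$

Apply the three lines theorem to $e^{s^2}\mathcal E(s,g)$ on $1-\sigma_1\le\sigma\le\sigma_1$. At $s_0$, the left line has weight $(\sigma_1-s_0)/(2\sigma_1-1)$, which lies in $[1/3,1/2]$. The resulting exponent of $H$ is therefore at most 0, and
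$$\mathcal E(s_0,g)\preceq R^{c_2}\mathcal Q_H(x)^{-A/3}.$$
Since $Z(s_0)\ne0$, the proposition follows from this and (5.2). ∎

## 6. Major arcs and eigenfunctions

We first identify $f_H$. Put
$$\mathcal W(h)=|\det h_{S\infty}|^{-s_1}\,W_\infty(\hat h_\infty)\prod_{v\in S}W_v(\hat h_v)\prod_{v\notin S}W_{\Pi_v}(h_v).$$
This is independent of $R$ by Lemma 4.3(ii), and $\mathcal W(1)\ne0$. Define $U(y,h)$ by (3.1), and put $U(0,h)=0$.

Let $M$ be a sufficiently high power of $\prod_{p\in S}p$, and let $\mathcal H$ be the set of positive integers $H\equiv1\pmod M$. By our normalization of the central character, $\mathcal W$ is invariant under the finite part of every scalar $H\in\mathcal H$. Hence, term by term,
$$U(y,hH_\infty^{-1})=U(y/H,h).\tag{6.1}$$
Moreover, all terms of $U(y,h)$ vanish unless $Myh$ is integral above $S$. Let $\Lambda_h$ be the lattice of the $y\in E^n$ for which $Myh$ is integral at all finite places.

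The terms of $f_H$ are represented by the block diagonal elements of $P(E^+)$. In a non-zero term, the middle entry $z$ is a unit at every finite place, by the description of the supports. Also $z\bar z=1$, so $z$ is a root of unity. Since $z\equiv1$ at the chosen places above $p_2$, which is odd and unramified, we have $z=1$. Therefore (5.1) and (6.1) give, for $H\in\mathcal H$,
$$f_H(x,h)=|\det h|^{s_1}H^{-ms_1}\sum_{y\in\Lambda_h}U(y/H,h)\,\psi_\infty(yx).\tag{6.2}$$
Together with Lemma 5.1, this computation also shows that every series (3.1) converges absolutely.

In the next lemma $\mathbb Z_{(M)}$ is the ring of rationals with denominator prime to $M$, $\mathbb Z_S=\prod_{p\in S}\mathbb Z_p$, and $\mathcal Q_H$ is defined as before, but relative to $\mathbb Z^m\subset\mathbb R^m$.

**Lemma 6.1.** *Let $u:\mathbb Z_{(M)}^m\to\mathbb C$. Suppose that for every $H\in\mathcal H$ the series*
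$$F_H(x)=H^{-m}\sum_{y\in\mathbb Z^m}u(y/H)e^{2\pi iy\cdot x}$$
*converges absolutely, and that $|F_H(x)|\le BH^{-m-1}$ whenever $\mathcal Q_H(x)>H^{1/30}$. Then $u$ extends to a continuous function on $\mathbb R^m\times\mathbb Z_S^m$. This function is $\ll B+\sup|F_{H_0}|$, where $H_0$ and the implied constant depend only on $m$ and $M$.*

*Proof.* Throughout, $H\ge H_0$ is large. For $\alpha\in(\mathbb Q/\mathbb Z)^m$ and $\beta\in\mathbb R^m$ write $F_H(\alpha,\beta)=F_H(\alpha+\beta/H)$. We call $\max(\mathrm{ord}\,\alpha,\|\beta\|)$ the height of $(\alpha,\beta)$. By orthogonality,
$$F_H(\alpha,\beta)=\sum_{c\alpha'=\alpha}F_{cH}(\alpha',\beta)\qquad(c\in\mathcal H).\tag{6.3}$$

Let $\Xi=(\mathbb Z[1/M]/\mathbb Z)^m\times\mathbb R^m$, the dual group of $\mathbb Z_S^m\times\mathbb R^m$. We claim that
$$|F_H(\alpha,\beta)|\le BH^{-m-1}\qquad\text{for }\ \mathrm{ord}\,\alpha\le H^{3/4},\ \|\beta\|\le H^{1/10},\tag{6.4}$$
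unless $(\alpha,\beta)$ lies in $\Xi$ and has height at most $H^{1/30}$.

Suppose first that the height exceeds $H^{1/30}$. If $\mathcal Q_H(\alpha+\beta/H)\le H^{1/30}$, then $\alpha$ is within $2H^{-9/10}$ of a point $\xi/d$ with $d\le H^{1/30}$. This forces $\alpha=\xi/d$ and then $\|\beta\|\le H^{1/30}$, a contradiction. So (6.4) follows from the hypothesis.

Suppose next that the height is at most $H^{1/30}$ and that a prime $p\nmid M$ divides $\mathrm{ord}\,\alpha$. Choose $c=p^jc'\in\mathcal H$ with $H^{1/4}\le p^j\le H^{1/3}$ and $c'\le M$. Every $\alpha'$ in (6.3) has order divisible by $p^j$ and at most $cH^{1/30}$. The first case applies to all $c^m$ terms, with $cH$ in place of $H$, and (6.4) follows.

Multiplication by $H$ is invertible on $\mathbb Z[1/M]/\mathbb Z$. Define a function on $\Xi$ by $\phi_H(\alpha,\beta)=F_H(H^{-1}\alpha,\beta)$ at heights up to $H^{1/30}$, and $\phi_H=0$ elsewhere.

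Let $c\in\mathcal H$ with $c\le H^2$, and consider a point of $\Xi$ of height at most $(cH)^{1/30}\le H^{1/10}$. Apply (6.3) at $H^{-1}\alpha$. Exactly one $\alpha'$ has order dividing a power of $M$, and (6.4) bounds all the other terms. Using (6.4) also for $F_H$, we get $|\phi_H-\phi_{cH}|\le2BH^{-m-1}$. The points in question form a set of measure $\ll H^{(2m+1)/10}\le H^m$, so
$$\|\phi_H-\phi_{cH}\|_1\ll B/H.$$
If $H\le H'\le H^2$, comparison with $\phi_{HH'}$ gives $\|\phi_H-\phi_{H'}\|_1\ll B/H$. By repeated squaring this holds for all $H'\ge H$. Hence $\phi_H$ converges in $L^1(\Xi)$ to a function $\phi$ with $\|\phi\|_1\ll B+\sup|F_{H_0}|$.

Finally, let $y\in\mathbb Z_{(M)}^m$, and let $H\to\infty$ through multiples of its denominator. The arcs $\alpha+\beta/H$ of height at most $H^{1/30}$ are disjoint, and they cover the set where $\mathcal Q_H\le H^{1/30}$. Fourier inversion and (6.4) give
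$$u(y)=H^m\int_{[0,1]^m}F_H(x)e^{-2\pi iHy\cdot x}dx=\int_\Xi\phi_H(\alpha,\beta)e^{-2\pi i(y\cdot\alpha+y\cdot\beta)}+O(B/H).$$
Here $y\cdot\alpha$ is computed in the $\mathbb Z_S$-module $\mathbb Z[1/M]/\mathbb Z$. Thus $u$ is the restriction of the Fourier transform of $\phi$. ∎

**Proposition 6.1.** *There is a non-zero smooth function of uniform moderate growth on $GL_n(E)\backslash GL_n(\mathbb A_E)$ which is spherical at every finite $w\notin S$ and has there the Hecke eigenvalues of $\Pi_w$.*

*Proof.* Choose a $\mathbb Z$-basis of $\Lambda_h$ whose transition matrix to a fixed basis of $\mathcal O^n$ has height $\preceq1$. Passing to the dual coordinates for $x$ changes $\mathcal Q_H(x)$ by a factor $\preceq1$. By (6.2), Proposition 5.1 and the choice of $b$ and $A$, the function $u(y)=U(y,h)$ satisfies the hypothesis of Lemma 6.1, with $B+\sup|F_{H_0}|\preceq1$.

The function $U(\cdot,h)$ vanishes outside $\mathbb Z_{(M)}\Lambda_h$, whose closure in $E_{S\infty}^n$ is open. So it has a continuous extension to $E^n_{S\infty}$, unique by weak approximation, and this extension is $\preceq1$. We keep the notation $U$ for it. It is jointly measurable in its two variables.

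For rational $y$, the function $U(y,\cdot)$ is spherical outside $S$ with the Hecke eigenvalues of $\Pi$, and
$$U(y,\delta h)=U(y\delta,h)\qquad(\delta\in GL_n(E)).$$
By continuity these properties hold for all $y\in E_{S\infty}^n$. Therefore each function
$$\varphi_y(h)=U(yh_{S\infty}^{-1},h)$$
is left $GL_n(E)$-invariant, has moderate growth, and has the required eigenvalues.

By the usual unfolding (see [CP, I, §6]), the Whittaker coefficient of $U(e_n,\cdot)$ is $\mathcal W\ne0$. Hence $U(e_n,h)\ne0$ on a set of positive measure. For each such $h$ we have $\varphi_y(h)\ne0$ on a non-empty open set of $y$. By Fubini's theorem, some $\varphi_y$ is not zero almost everywhere. Its right convolution with a suitable test function on $GL_n(E_{S\infty})$ has all the stated properties. ∎

**Lemma 6.2.** *If a function $\varphi$ as in Proposition 6.1 exists, then there is an isobaric automorphic representation $\pi$ with $\pi_w\simeq\Pi_w$ for all finite $w\notin S$.*

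*Proof.* Take a standard parabolic subgroup, possibly $GL_n$ itself, which is minimal among those along which $\varphi$ has a non-zero constant term. Let $L=\prod_{j=1}^lGL_{n_j}$ be its Levi subgroup. After translating $\varphi$ above $S\infty$, the normalized constant term $\varphi_L$ is non-zero on $L(\mathbb A_E)$. It is cuspidal, hence rapidly decreasing on each coset of $L(\mathbb A_E)^1$ [MW, §I.2].

There are therefore unitary cuspidal representations $\pi_j$, trivial on $\mathbb R_{>0}$, and a vector $\phi\in\bigotimes\pi_j$, spherical outside $S$, such that
$$\Phi(\mathbf x)=\int_{L(E)\backslash L(\mathbb A_E)^1}\varphi_L(ga_{\mathbf x})\overline{\phi(g)}\,dg$$
is a non-zero smooth function on $\mathbb R^l$. Here $a_{\mathbf x}$ is the positive central archimedean element whose $j$-th block has $|\det|=e^{x_j}$.

Fix $w\notin S$. Let $\alpha_{ji}$ be the Satake parameters of $\pi_{j,w}$, let $P_w$ be the monic polynomial whose roots are those of $\Pi_w$, and let $T_j$ be translation of $x_j$ by $-\log q_w$. The Hecke equations for $\varphi$ give
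$$\prod_{j,i}(X-\alpha_{ji}T_j)\,\Phi=P_w(X)\,\Phi\tag{6.5}$$
as polynomials in $X$. Substituting $X=\alpha_{j1}T_j$, we get $P_w(\alpha_{j1}T_j)\Phi=0$.

Using two places of different residue characteristic, we obtain in each variable two difference equations with incommensurable steps. The smooth solutions of the first are finite sums of functions $x^ie^{zx}$ times periodic functions. The second equation allows only finitely many Fourier modes in these periodic functions. So the translates of $\Phi$ span a finite-dimensional space, and this space contains an exponential $e^{\sum z_jx_j}$.

This exponential satisfies (6.5) for every $w\notin S$. Hence the roots of $P_w$ are the numbers $\alpha_{ji}q_w^{-z_j}$, and we take $\pi=\boxplus_j\pi_j|\det|^{z_j}$. ∎

## 7. Conclusion of the proof

*Proof of Theorem 1.2.* Let first $K=E$ be a CM field. We apply Proposition 6.1 and Lemma 6.2, and undo the twists of Section 4, which are unramified above $p_0$. This gives an isobaric $\pi$ agreeing with $\Pi$ at almost all places, including those above $p_0$. By [JS], $\pi$ is independent of the good prime $p_0$.

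Let now $K$ be totally real. We use a patching argument of the kind found in [Ra, §3.6]. For each $E=KE_0$ we have an isobaric $\pi_E$, which is Galois invariant by [JS]. By [AC, Chapter 3] it is the base change of an isobaric representation over $K$.

Fix one such field $E_1$, with quadratic character $\chi_1$, and a descent $\pi=\boxplus\pi_j$ of $\pi_{E_1}$. We claim that one of the finitely many representations $\boxplus\pi_j\chi_1^{e_j}$, $e_j\in\{0,1\}$, agrees with $\Pi$ above all good primes. Suppose not, and choose for each of them a good prime where it fails. Take $E_0$ split at all these primes, and let $\pi'$ be a descent of $\pi_E$.

The base changes of $\pi$ and $\pi'$ to $EE_1$ agree almost everywhere. Hence $\boxplus_\chi\pi\chi\simeq\boxplus_\chi\pi'\chi$, where $\chi$ runs over the characters of $\mathrm{Gal}(EE_1/K)$. It follows that $\pi'$ is obtained by twisting each $\pi_j$ by such a character. At all places split in $E$, therefore, $\pi'$ agrees with one fixed representation from our list. But $\pi'$ agrees with $\Pi$ above all the chosen primes, a contradiction. ∎

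The remaining Euler factors are handled by the argument of Murty–Murty [MM].

**Lemma 7.1.** *Let $\pi$ be an isobaric sum of unitary cuspidal representations. Let $F$ and $F^*$ be Euler products agreeing with $L(s,\pi)$ and $L(s,\tilde\pi)$ at almost all rational primes. Suppose that their local factors are reciprocals of polynomials in $p^{-s}$, holomorphic for $\sigma\ge1/2$, and that $\gamma(s)F(s)=C\,\overline\gamma(1-s)F^*(1-s)$ for a $\gamma$-factor $\gamma$ and a constant $C\ne0$. Then $F(s)=L(s,\pi)$.*

*Proof.* The quotient $\gamma(s)F(s)/\Lambda(s,\pi)$ is a finite product of quotients of local factors. The local factors of $\pi$ are holomorphic for $\sigma\ge1/2$ [JS], so this quotient has no zeros or poles there. By the functional equations it has none for $\sigma\le1/2$ either. Hence $F(s)/L(s,\pi)$ has only finitely many zeros and poles in each vertical strip.

If the factors at a prime $p$ were different, their quotient would have zeros or poles along a progression with difference $2\pi i/\log p$. The other primes can cancel only finitely many of these points. ∎

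*Proof of Corollary 1.1.* By the Ramanujan axiom, the Satake parameters of $\Pi$ have modulus at most 1. Their product has modulus 1, so they all have modulus 1. Hence the cuspidal constituents of the representation $\pi$ given by Theorem 1.2 are unitary. Lemma 7.1 with $F^*=\overline F$ gives $F(s)=L(s,\pi)$. Comparing the two functional equations by Stirling's formula gives the degree and the conductor. ∎

*Proof of Theorem 1.1.* Let $\Pi_v$ correspond to the Weil–Deligne representation of $\rho$ at $v$, twisted by $|\cdot|^{\mathsf w/2}$. The character $\det\rho$ is de Rham, so it comes from an algebraic Hecke character, and $\Pi$ is a datum. Let $E=K$ in the CM case and $E=KE_0$ in the totally real case. For $\eta$ of finite order and $\Sigma\in\mathcal T_k$, consider the pure representation
$$V=\mathrm{Ind}_E^{\mathbb Q}\big(\rho|_E\otimes\eta\otimes\rho_\Sigma\big).$$
We have $L(s+\mathsf w/2,V)=L(s,\Pi_E\eta\times\Sigma)$. The finite $\varepsilon$-factors agree up to a constant of modulus 1 depending only on $E$ and $n$.

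The Hodge–Tate weights of $V$ are the same for all $\Sigma\in\mathcal T_k$, and for large $k$ none of them equals $\mathsf w/2$. So no constituent of $V$ is a power of the cyclotomic character. Moreover, the archimedean $L$- and $\varepsilon$-factors of $V$ are independent of $\Sigma$. Conjecture HW for the constituents of $V$ now gives the required holomorphy and (1.2), with
$$\gamma(s)=\prod_{a<\mathsf w/2}(2\pi)^{-s}\Gamma(s+\mathsf w/2-a),$$
where $a$ runs over the Hodge–Tate weights. Thus Theorem 1.2 provides an isobaric $\pi$ matching $\rho$ almost everywhere.

The Satake parameters of $\pi$ have modulus 1 almost everywhere, so its cuspidal constituents are unitary. By [JS] and [Sh1], the order of the pole of $L^S(s,\pi\times\tilde\pi)$ at $s=1$ is at least the number of these constituents. For large $S$ this function equals $L^S(s,\mathrm{Ind}_K^{\mathbb Q}(\rho\otimes\rho^\vee))$. The induced representation contains the trivial one exactly once, so by Conjecture HW the pole is at most simple. Hence $\pi$ is cuspidal.

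It remains to check the local hypothesis of Lemma 7.1, for which we use Deligne's tensor power argument [De, §1.8]. Let $V_0=\mathrm{Ind}_K^{\mathbb Q}\rho$, and let $\alpha$ be a reciprocal root of its Euler factor at $p$. Then $\alpha^j$ is a reciprocal root of the factor of $V_0^{\otimes j}$. By Conjecture HW, $L(s,V_0^{\otimes j})$ is holomorphic for $\sigma>1+j\mathsf w/2$. In that half-plane the product of all but finitely many Euler factors converges to a non-zero value, and Euler factors never vanish. So the factor at $p$ has no pole there, that is, $|\alpha|^j\le p^{1+j\mathsf w/2}$.

Letting $j\to\infty$ gives $|\alpha|\le p^{\mathsf w/2}$. The same argument applies to $\rho^\vee$, and Lemma 7.1 gives $L(s+\mathsf w/2,\rho)=L(s,\pi)$. ∎
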